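\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\renewcommand{\c}{\mathbf c}
\newcommand{\e}{\mathbf e}
\newcommand{\g}{\mathfrak g}
\newcommand{\qg}{\mathbf G}
\newcommand{\inc}{\operatorname{in}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\newcommand{\udim}{\operatorname{\underline{dim}}}

\title[Roots and dominance]{Roots and dominance:\\ $\mathbf c$-vectors, scattering walls\\ and a conjecture of Zelevinsky}
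\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zelevinsky conjectured that every $\c$-vector of a skew-symmetrizable exchange matrix $B$ is a root of the Kac--Moody root system attached to $B$.
This was known when $B$ is skew-symmetric, acyclic, or of finite type.
We prove it for every $B$.
More generally, we show that each wall of the cluster scattering diagram is orthogonal to a root and is made up of stability conditions for a species without relations.
We also show that the Gram matrix of the positive $\c$-vectors of a seed dominates the corresponding part of the Cartan matrix of that seed.
One step resembles Reading's dominance phenomena, in which erasing edges coarsens a fan.
We use a similar comparison to place the scattering diagram of $B$ inside the scattering diagram of an acyclic matrix of twice the size.
\end{abstract}

\maketitle

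\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{intro sec}
Let $B=[b_{ij}]$ be an \newword{exchange matrix}: a square integer matrix, indexed by a finite set $I$, for which there are positive integers $d_i$ with $d_ib_{ij}=-d_jb_{ji}$.
The \newword{Cartan companion} $A(B)=[a_{ij}]$ has $a_{ii}=2$ and $a_{ij}=-|b_{ij}|$ for $i\neq j$.
Write $\Phi(B)\subset\Z^I$ for its Kac--Moody root system, imaginary roots included.
The simple roots are the unit vectors $\e_i$, and the simple reflections are $s_i(\e_j)=\e_j-a_{ij}\e_i$.

Following Reading \cite{dominance}, we say that one matrix \newword{dominates} another if each entry of the second lies weakly between zero and the corresponding entry of the first.
Reading found that the mutation fan and the scattering fan of a dominating exchange matrix frequently refine those of the dominated matrix.
In this paper, we use a comparison of a similar kind.
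To prove that the walls of one scattering diagram are orthogonal to roots, we exhibit a finer diagram whose walls can be understood by representation theory.

\subsection{$\c$-vectors}
Place $B$ above an identity matrix and apply a sequence of matrix mutations.
We index the result by a \newword{seed} $t$, and write $B_t=[b^t_{ij}]$ for its top half.
The columns $\c_k=\c_{k;t}$ of its bottom half are the \newword{$\c$-vectors} of $t$ (see \cite{ca4}).
Each $\c$-vector is \newword{positive} or \newword{negative}, meaning that its nonzero entries all have one sign \cite{DWZ,GHKK}.
Our first theorem is a conjecture of Zelevinsky, recorded by Nakanishi and Stella \cite[Section~1]{NS}.

\begin{theorem}\label{root thm}
For every exchange matrix $B$, every $\c$-vector is a root in $\Phi(B)$.
\end{theorem}

The \newword{Euler form} $E=E_B$ is the bilinear form on $\Z^I$ with $E(\e_i,\e_i)=d_i$ and $E(\e_i,\e_j)=-d_i[b_{ij}]_+$ for $i\neq j$, where $[x]_+=\max(x,0)$.
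Its symmetrization $(\beta,\gamma)=E(\beta,\gamma)+E(\gamma,\beta)$ satisfies $(\e_i,\e_j)=d_ia_{ij}$.
The next example shows that Theorem~\ref{root thm} cannot be proved by realizing each mutation as a reflection.

\begin{example}\label{main ex}
Take $B=\begin{bsmallmatrix*}[r]0&1&-1\\-1&0&1\\2&-2&0\end{bsmallmatrix*}$ and $(d_1,d_2,d_3)=(2,2,1)$.
Mutating at $3$ and then at $2$ produces the $\c$-vector $\c=\e_1+\e_2+2\e_3$.
We have $E(\c,\c)=-2$, so $\c$ is not in the Weyl group orbit of a simple root.
It has connected support, and its pairings with $\e_1,\e_2,\e_3$ are $-2,-2,0$, so it is an imaginary root.
\end{example}

\subsection{Walls}
The $\c$-vectors are normal vectors to some of the walls of the \newword{cluster scattering diagram} of $B$, constructed in \cite{GHKK}.
We prove Theorem~\ref{root thm} by treating all walls at once.
For each prime power $q$, the matrix $B$ defines a \newword{species} over $\F_q$, which is the usual substitute for a quiver when $B$ is not skew-symmetric.
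(See Section~\ref{species sec}.)
The species may have oriented cycles, and we impose no relations on its representations.
Given a primitive vector $\alpha\in\Z^I$, a linear functional $\theta:\Z^I\to\R$ is \newword{$\alpha$-generic} if its kernel is $\Z\alpha$.

\begin{theorem}\label{wall thm}
Let $B$ be any exchange matrix and let $\alpha$ be a primitive vector with nonnegative entries.
Suppose the cluster scattering diagram of $B$ has a nontrivial wall element at an $\alpha$-generic point $\theta$.
\begin{enumerate}
\item For all sufficiently large $q$, the species of $B$ over $\F_q$ has a $\theta$-stable representation whose dimension vector is a multiple of $\alpha$.
If $\theta$ lies in the cone of a seed, then the dimension vector can be taken to be $\alpha$.
\item The vector $\alpha$ is a positive root in $\Phi(B)$.
\end{enumerate}
\end{theorem}

The cones of seeds are defined in Theorem~\ref{GHKK thm}.
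By Theorem~\ref{wall thm}(1), every positive $\c$-vector is in fact a Schur root of the species.
We do not determine which Schur roots occur.

\subsection{Dominance between seeds}
The next theorem relates the initial matrix $B$ to the mutated matrix $B_t$.

\begin{theorem}\label{gram thm}
Suppose $\c_i$ and $\c_j$ are $\c$-vectors of the same seed $t$, both positive or both negative, possibly with $i=j$.
Then
\[E_B(\c_i,\c_j)\le E_{B_t}(\e_i,\e_j).\]
In particular, $(\c_i,\c_i)\le 2d_i$, and $(\c_i,\c_j)\le-d_i|b^t_{ij}|$ if $i\neq j$.
\end{theorem}

Thus, off the diagonal, the matrix $[(\c_i,\c_j)/d_i]$ formed from the positive $\c$-vectors of $t$ dominates the corresponding submatrix of $A(B_t)$.
The same holds for the negative $\c$-vectors.
The inequalities can be strict.
If we mutate the matrix of Example~\ref{main ex} at $1$, then $\c_2=\e_1+\e_2$, $\c_3=\e_3$ and $b^t_{23}=0$, while $E(\c_2,\c_3)=E(\c_3,\c_2)=-2$.
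Here the Euler form retains a $2$-cycle that mutation has cancelled.

\subsection{Outline of the method}
One way to produce a dominated matrix is to split the indices into two sets and \newword{erase} all edges between them, that is, to set the corresponding entries to zero.
Reading showed that this coarsens the mutation fan \cite[Theorem~1.8]{dominance}.
Proposition~\ref{erase prop} is the counterpart for scattering diagrams, and we use it twice.

First, we attach to $B$ an acyclic matrix $\bar B$ with two indices $i'$ and $i''$ for each $i\in I$.
It dominates a disjoint union of matrices of type $A_2$, one on each pair $\{i',i''\}$.
We magnify the scattering diagram of $\bar B$ at a point lying on the diagonal wall of every one of these copies of $A_2$.
The magnified diagram has the same lattice and skew form as the diagram of $B$.
It has all of the initial walls of $B$, along with some unwanted incoming walls.

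Second, we regard the unwanted walls as new indices of a larger exchange matrix~$\hat B$.
Erasing the edges between the old and new indices recovers $B$.
Together with the positivity theorem of \cite{GHKK}, this shows that every wall for $B$ is present in the magnified diagram.
Since $\bar B$ is acyclic, its walls can be analyzed by counting representations over finite fields.

\subsection{Related work}
For acyclic $B$, the $\c$-vectors are real roots and were described by Speyer and Thomas \cite{ST}.
Nakanishi and Stella \cite{NS} proved Theorem~\ref{root thm} for all $B$ of finite type.
For skew-symmetric $B$, the positive $\c$-vectors are dimension vectors of indecomposable modules over a Jacobian algebra, by work of Nagao \cite{Nagao} and N\'ajera Ch\'avez \cite{NC} building on \cite{DWZ}.
Kac's theorem then gives Theorem~\ref{root thm} in that case, and the same modules give Theorem~\ref{gram thm}.
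That argument needs a nondegenerate potential.
Versions of the theory of potentials exist for various classes of skew-symmetrizable matrices \cite{Demonet,LZ}; see also the recent work of Fei \cite{Fei}.
Our proof uses no potential and no unfolding of the mutation class.
To our knowledge, the general case of Theorem~\ref{root thm} is new.

Several of our tools are borrowed.
The restriction of a scattering diagram to a submatrix is due to Muller \cite{Muller}.
Treating incoming walls as basis vectors of a new lattice is a form of the change-of-lattice trick of \cite{GPS} and \cite[Appendix~C]{GHKK}.
The count in Section~\ref{count sec} is Reineke's Harder--Narasimhan recursion \cite{Reineke}, interpreted as a scattering diagram as in Bridgeland \cite{Bridgeland}.
The bipartite double is a standard device in the invariant theory of quivers (see for example \cite{Schofield}).
What we add is the comparison, in Propositions~\ref{compare prop} and~\ref{double prop}, between an arbitrary cluster scattering diagram and that of its double.

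\medskip\noindent\textbf{Plan for the rest of the paper.}
Section~\ref{scat sec} recalls scattering diagrams and proves the comparison results.
Section~\ref{acyc sec} treats species and acyclic matrices, and Section~\ref{double sec} treats the double.
The three theorems above are proved in Section~\ref{proof sec}.

\section{Comparing scattering diagrams}\label{scat sec}
In this section only, the $d_i$ may be arbitrary positive rational numbers.

\subsection{Factorizations}
Let $N=\Z^I$, let $N^+$ be the set of nonzero vectors in $N$ with nonnegative entries, and let $|\beta|$ be the sum of the entries of $\beta$.
Let $N^\circ$ be the lattice spanned by the vectors $\e_i/d_i$.
Define a skew-symmetric form by $\omega(\e_i,\e_j)=d_ib_{ij}$.
Then $\omega(N^\circ,N)\subseteq\Z$ and
\begin{equation}\label{omega E}
\omega(\beta,\gamma)=E(\gamma,\beta)-E(\beta,\gamma).
\end{equation}
Let $V=\Hom(N,\R)$, and write $\theta^\perp\subseteq N$ for the kernel of $\theta\in V$.
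The letter $\alpha$ always denotes a primitive vector in $N^+$.

Let $\g$ be the Lie algebra of possibly infinite sums $\sum_{\beta\in N^+}a_\beta X_\beta$ with $a_\beta\in\Q$, where $[X_\beta,X_\gamma]=\omega(\beta,\gamma)X_{\beta+\gamma}$.
Let $G=\exp\g$ be the corresponding pro-unipotent group.
The \newword{support} of $h\in G$ is the set of $\beta$ such that $X_\beta$ occurs in $\log h$.
We write $h\equiv_Kh'$ if $\log h$ and $\log h'$ agree in all degrees $\beta$ with $|\beta|\le K$.
This is congruence modulo a normal subgroup.

For each $\theta\in V$, every $h\in G$ has a unique factorization
\begin{equation}\label{factor}
h=h_+\,h_\theta\,h_-
\end{equation}
whose factors are supported where $\theta>0$, $\theta=0$ and $\theta<0$ respectively.
It is constructed degree by degree, and it is also unique modulo $\equiv_K$.
Consistent scattering diagrams, up to equivalence, correspond to elements $h\in G$, and the \newword{wall element} at an $\alpha$-generic point $\theta$ is $h_\theta$.
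(See \cite{KS} and \cite[Theorem~1.17]{GHKK}.)
We will work directly with $h$.

Write $h[\alpha]$ for the exponential of the part of $\log h$ whose degrees are multiples of $\alpha$.
When $\theta(\alpha)=0$, set
\[w_h(\theta,\alpha)=(h_\theta)[\alpha].\]
This equals $h_\theta$ if $\theta$ is $\alpha$-generic.
Let $p(\alpha)=\omega(\,\cdot\,,\alpha)\in V$.
The \newword{incoming component} of $h$ at $\alpha$ is $\inc_\alpha(h)=w_h(p(\alpha),\alpha)$.

We say that $\alpha$ is \newword{central at $\theta$} if $\theta(\alpha)=0$ and $\omega(\alpha,\beta)=0$ for all $\beta\in\theta^\perp$.
This holds if $\theta$ is $\alpha$-generic, and it holds if $\theta=p(\alpha)$.
We say that $\theta'$ is \newword{$K$-near} $\theta$ if $\theta'(\beta)$ has the same sign as $\theta(\beta)$ for every $\beta\in N^+$ with $|\beta|\le K$ and $\theta(\beta)\neq0$.
The points $K$-near $\theta$ form a neighborhood of $\theta$.

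\begin{lemma}\label{local lem}
Let $h,h'\in G$, and suppose $\theta'$ is $K$-near $\theta$.
\begin{enumerate}
\item $h_{\theta'}\equiv_K(h_\theta)_{\theta'}$.
\item If $\alpha$ is central at $\theta$ and $\theta'(\alpha)=0$, then $w_h(\theta',\alpha)\equiv_Kw_h(\theta,\alpha)$.
\item If $\inc_\alpha(h)\equiv_K\inc_\alpha(h')$ for all $\alpha$, then $h\equiv_Kh'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=h_\theta$, and let $u=u_+u_{\theta'}u_-$ be its factorization at $\theta'$.
Then $h=(h_+u_+)\,u_{\theta'}\,(u_-h_-)$.
Modulo $\equiv_K$, this is the factorization of $h$ at $\theta'$, which proves (1).

Suppose $\alpha$ is central at $\theta$.
If $\beta,\gamma\in\theta^\perp$ and $\beta+\gamma\in\Z\alpha$, then $\omega(\beta,\gamma)=\omega(\beta,\beta+\gamma)=0$.
By the Baker--Campbell--Hausdorff formula, $x\mapsto x[\alpha]$ is therefore a homomorphism on the group of elements supported in $\theta^\perp$.
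It kills $u_+$ and $u_-$, because $\theta'(\alpha)=0$.
Hence $u[\alpha]=u_{\theta'}[\alpha]$, and (2) follows from (1).

For (3), suppose $h\equiv_{m-1}h'$ with $m\le K$.
Then $h'\equiv_mh\exp(\sum_{|\beta|=m}z_\beta X_\beta)$, and the second factor is central modulo $\equiv_m$.
So if $\beta$ is a multiple of $\alpha$ with $|\beta|=m$, then the coefficients of $X_\beta$ in $\log\inc_\alpha(h')$ and $\log\inc_\alpha(h)$ differ by $z_\beta$.
Thus every $z_\beta$ is zero, and (3) follows by induction on $m$.
\end{proof}

\subsection{The cluster scattering diagram}
For $\beta\in N^+$ and $s\in\Q$, let
\[\Psi[\beta]^s=\exp\Bigl(s\sum_{m\ge1}\frac{(-1)^{m-1}}{m^2}X_{m\beta}\Bigr).\]
The elements supported on multiples of $\alpha$ form an abelian group.
Each is uniquely a product $\prod_{m\ge1}\Psi[m\alpha]^{s_m}$, and its class modulo $\equiv_K$ determines and is determined by the $s_m$ with $m|\alpha|\le K$.
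We call the element \newword{positive} if $s_m\ge0$ and $s_mm\alpha\in N^\circ$ for all $m$.
Products of positive elements are positive.
We write $u\le u'$ if $u^{-1}u'$ is positive.

The following theorem collects the results that we need from \cite{GHKK}.
Part (1) is Proposition~1.20 and Theorem~1.21 there, and part (2) is Theorem~1.13.
Part (3) is the description of the cluster chambers given by Theorem~1.24, Construction~1.30, Theorem~2.13 and Section~5, with the formula for $\omega(\c_i,\c_j)$ also appearing in \cite{NZ}.
An exposition in terms of the elements $\Psi[\beta]$ is in \cite[Parts~II and~III]{Nakanishi}.

\begin{theorem}\label{GHKK thm}
Let $B$ be an exchange matrix.
\begin{enumerate}
\item There is a unique element $g=g(B)\in G$ with $\inc_{\e_i}(g)=\Psi[\e_i]^{1/d_i}$ for all $i\in I$ and $\inc_\alpha(g)=1$ for all other $\alpha$.
It corresponds to the cluster scattering diagram of $B$.
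\item If $\theta$ is $\alpha$-generic, then $g_\theta$ is positive.
\item The $\c$-vectors of a seed $t$ form a basis of $N$, and $\omega(\c_i,\c_j)=d_ib^t_{ij}$.
Let $\c_k^+$ be the one of $\pm\c_k$ that lies in $N^+$, and define the \newword{cone of $t$} to be
\[C_t=\{\theta\in V:\theta(\c_k)\ge0\text{ for all }k\}.\]
If $\theta$ is $\alpha$-generic and in the interior of $C_t$, then $g_\theta=1$.
If $\theta\in C_t$ is $\c_k^+$-generic, then $g_\theta=\Psi[\c^+_k]^{1/d_k}$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{convention remark}
The numbers called $d_i$ in \cite{GHKK} are proportional to our $1/d_i$.
Rescaling all of our $d_i$ by a common factor only rescales the $X_\beta$, and does not affect positivity.
The injectivity assumption of \cite{GHKK} is met by passing to principal coefficients, which changes neither $G$ nor $g$, so $\omega$ may be degenerate.
Sign conventions vary in the literature.
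In ours, if $b_{12}=-b_{21}=1$ and $d_1=d_2=1$, then $g=\Psi[\e_1]\Psi[\e_2]=\Psi[\e_2]\Psi[\e_1+\e_2]\Psi[\e_1]$.
\end{remark}

\begin{cor}\label{central cor}
If $\alpha$ is central at $\theta$, then $w_{g(B)}(\theta,\alpha)$ is positive.
\end{cor}
\begin{proof}
The $\alpha$-generic points are dense in the hyperplane orthogonal to $\alpha$.
For each $K$, choose one that is $K$-near $\theta$, and apply Lemma~\ref{local lem}(2) and Theorem~\ref{GHKK thm}(2).
\end{proof}

\subsection{Erasing edges}
For $J\subseteq I$, let $B_J$ be the principal submatrix indexed by $J$, and let $\theta_J$ be the restriction of $\theta$ to $\Z^J$.
Sending $X_\beta$ to zero for each $\beta\not\in\Z^J$ defines a homomorphism $\rho_J$ from $G$ to the group associated to $B_J$.
By the uniqueness in \eqref{factor}, $\rho_J(h_\theta)=(\rho_Jh)_{\theta_J}$.
Hence
\begin{equation}\label{restrict}
w_h(\theta,\alpha)=w_{\rho_Jh}(\theta_J,\alpha)\qquad\text{whenever }\alpha\in\Z^J\text{ and }\theta(\alpha)=0.
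\end{equation}
The following proposition is essentially in \cite{Muller}.

\begin{prop}\label{erase prop}
If $\alpha\in\Z^J$ and $\theta(\alpha)=0$, then $w_{g(B)}(\theta,\alpha)=w_{g(B_J)}(\theta_J,\alpha)$.
In particular, this element is unchanged when the edges between $J$ and $I\setminus J$ are erased.
\end{prop}
\begin{proof}
For $\alpha\in\Z^J$, the functional $p(\alpha)$ restricts to the corresponding functional for $B_J$.
By \eqref{restrict}, $\rho_Jg(B)$ has the incoming components that characterize $g(B_J)$.
Thus $\rho_Jg(B)=g(B_J)$, and we apply \eqref{restrict} again.
\end{proof}

Call $B$ \newword{acyclic} if $I$ can be identified with $\{1,\ldots,r\}$ so that $b_{ij}>0$ implies $i<j$.
We include a proof of the following well-known formula.

\begin{lemma}\label{acyc lem}
If $B$ is acyclic and so ordered, then $g(B)=\Psi[\e_1]^{1/d_1}\cdots\Psi[\e_r]^{1/d_r}$.
\end{lemma}
\begin{proof}
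Call the product $h$.
To compute $\inc_\alpha(h)$, we may assume by \eqref{restrict} that all entries of $\alpha$ are nonzero.
The case $r=1$ is clear, so let $r>1$ and write $h=h'\Psi[\e_r]^{1/d_r}$.
For $\theta=p(\alpha)$ we have $\theta(\e_r)=\sum_id_rb_{ri}\alpha_i\le0$.
If $\theta(\e_r)<0$, then $h_\theta=h'_\theta$.
If $\theta(\e_r)=0$, then every $b_{ri}$ is zero, so $\Psi[\e_r]^{1/d_r}$ is central in $G$ and $h_\theta=h'_\theta\Psi[\e_r]^{1/d_r}$.
In either case, no multiple of $\alpha$ is in the support of $h_\theta$.
\end{proof}

\subsection{Adding incoming walls}
The next proposition says that additional positive incoming walls can only enlarge the cluster scattering diagram.

\begin{prop}\label{compare prop}
Suppose $h\in G$ satisfies $\inc_\alpha(g(B))\le\inc_\alpha(h)$ for all $\alpha$.
Then $g(B)_\theta\le h_\theta$ for every $\alpha$ and every $\alpha$-generic $\theta$.
\end{prop}
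\begin{proof}
It is enough to prove the conclusion modulo $\equiv_K$ for each $K$.
Fix $K$.
By hypothesis, there is a finite set $\hat I\supseteq I$, with vectors $\beta_a\in N^+$ and rational numbers $s_a>0$ for $a\in\hat I$, having the following properties.
Each $s_a\beta_a$ lies in $N^\circ$.
For $i\in I$, we have $\beta_i=\e_i$ and $s_i=1/d_i$.
Finally, for every $\alpha$,
\begin{equation}\label{incoming h}
\inc_\alpha(h)\equiv_K\prod_{a\,:\,\beta_a\in\Z\alpha}\Psi[\beta_a]^{s_a}.
\end{equation}
Define $\hat b_{ab}=\omega(s_a\beta_a,\beta_b)$ for $a,b\in\hat I$.
These are integers, so they form an exchange matrix $\hat B$ with $\hat d_a=1/s_a$, and $\hat B_I=B$.
We put hats on all objects associated to $\hat B$, and write $\hat g=g(\hat B)$.

Let $\pi:\hat N\to N$ send $\e_a$ to $\beta_a$.
Then $\hat\omega$ is the pullback of $\omega$, and $\pi(\hat N^\circ)\subseteq N^\circ$.
Each vector in $N^+$ has finitely many preimages in $\hat N^+$.
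So $X_\beta\mapsto X_{\pi\beta}$ defines a homomorphism $\pi:\hat G\to G$, which takes positive elements to positive elements.
The uniqueness in \eqref{factor} gives $(\pi\hat g)_\theta=\pi(\hat g_{\theta\circ\pi})$.
Therefore, whenever $\theta(\alpha)=0$,
\begin{equation}\label{push}
w_{\pi\hat g}(\theta,\alpha)=\prod_{\hat\alpha}\pi\bigl(w_{\hat g}(\theta\circ\pi,\hat\alpha)\bigr),
\end{equation}
where $\hat\alpha$ runs over the primitive vectors in $\hat N^+$ with $\pi\hat\alpha\in\Z\alpha$.

First take $\theta=p(\alpha)$.
For each $\hat\alpha$ in \eqref{push}, the functional $\hat p(\hat\alpha)$ is a positive multiple of $\theta\circ\pi$.
Thus the factors in \eqref{push} are the elements $\pi(\inc_{\hat\alpha}(\hat g))$, and their product is the right side of \eqref{incoming h}.
By Lemma~\ref{local lem}(3), $h\equiv_K\pi\hat g$.

Now take $\theta$ to be $\alpha$-generic.
The kernel of $\theta\circ\pi$ is $\pi^{-1}(\Z\alpha)$, on which $\hat\omega$ vanishes.
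So each $\hat\alpha$ in \eqref{push} is central at $\theta\circ\pi$, and every factor is positive by Corollary~\ref{central cor}.
One of the vectors $\hat\alpha$ is $\alpha$ itself, viewed in $\Z^I\subseteq\hat N$.
By Proposition~\ref{erase prop}, its factor is $g(B)_\theta$.
Hence $g(B)_\theta\le(\pi\hat g)_\theta\equiv_Kh_\theta$.
\end{proof}

\section{Species and acyclic matrices}\label{acyc sec}
From here on, the $d_i$ are positive integers.

\subsection{Species}\label{species sec}
Fix a prime power $q$.
Inside an algebraic closure of $\F_q$, let $F_i$ be the extension of $\F_q$ of degree $d_i$.
When $b_{ij}>0$, let $F_{ij}$ be the extension of degree $d_ib_{ij}=d_j|b_{ji}|$, which contains both $F_i$ and $F_j$.
These fields form the \newword{species of $B$} over $\F_q$.
A \newword{representation} $M$ consists of finite-dimensional $F_i$-vector spaces $M_i$, together with an $F_j$-linear map $M_i\otimes_{F_i}F_{ij}\to M_j$ whenever $b_{ij}>0$.
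Its \newword{dimension vector} is $\udim M=(\dim_{F_i}M_i)_{i\in I}$.
The category of representations is hereditary, and by \cite{Ringel},
\begin{equation}\label{euler}
\dim_{\F_q}\Hom(M,M')-\dim_{\F_q}\Ext^1(M,M')=E(\udim M,\udim M').
\end{equation}

The representations with $M_i=F_i^{\beta_i}$ form an $\F_q$-vector space $R_\beta(q)$ of dimension $\sum_{i,j}d_i[b_{ij}]_+\beta_i\beta_j$.
The isomorphism classes are the orbits of $\GL_\beta(q)=\prod_i\GL_{\beta_i}(F_i)$.
We abbreviate $\theta(\udim M)$ to $\theta(M)$.
Following King \cite{King}, $M$ is \newword{$\theta$-semistable} if $\theta(M)=0$ and $\theta(U)\ge0$ for all subrepresentations $U$.
It is \newword{$\theta$-stable} if also $M\neq0$ and $\theta(U)>0$ whenever $0\neq U\neq M$.
A stable representation has a field as its endomorphism ring, and so is indecomposable.
Let $R^\theta_\beta(q)\subseteq R_\beta(q)$ be the set of $\theta$-semistable representations.

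We use the following extension of Kac's theorem, proved in \cite{DX,Hubery}.
It does not depend on the orientation of the species.

\begin{theorem}\label{kac thm}
For any exchange matrix $B$ and any $q$, the dimension vector of an indecomposable representation of the species of $B$ is a positive root in $\Phi(B)$.
\end{theorem}

\subsection{Counting semistable representations}\label{count sec}

\begin{prop}\label{count prop}
Suppose $B$ is acyclic, and let $\theta\in V$.
There are rational functions $\kappa_\beta(v)\in\Q(v)$, for $\beta\in N^+\cap\theta^\perp$, with the following properties.
\begin{enumerate}
\item $\kappa_\beta(\sqrt q)=q^{E(\beta,\beta)/2}\,|R^\theta_\beta(q)|\,/\,|\GL_\beta(q)|$ for every prime power $q$.
\item If $\kappa_\beta=0$ whenever $|\beta|\le K$, then $g(B)_\theta\equiv_K1$.
\item If $\theta$ is $\alpha$-generic, then the coefficient of $X_\alpha$ in $\log g(B)_\theta$ is the value of $(v-v^{-1})\kappa_\alpha(v)$ at $v=1$.
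\end{enumerate}
\end{prop}
\begin{proof}
Order $I$ as in Lemma~\ref{acyc lem}.
Consider formal series over $\Q(v)$ in symbols $Y^\beta$, for $\beta\in N^+\cup\{0\}$, with $Y^\beta Y^\gamma=v^{\omega(\beta,\gamma)}Y^{\beta+\gamma}$.
Put $v_i=v^{d_i}$ and let $\qg=\qg_1\cdots\qg_r$, where
\[\qg_i=\sum_{m\ge0}\frac{v_i^{m^2}\,Y^{m\e_i}}{\prod_{l=0}^{m-1}(v_i^{2m}-v_i^{2l})}
=\exp\sum_{m\ge1}\frac{(-1)^{m-1}\,Y^{m\e_i}}{m\,(v_i^m-v_i^{-m})}.\]
(The second equality is the standard identity for the quantum dilogarithm.)
As in \eqref{factor}, there is a unique factorization $\qg=\qg_+\qg_\theta\qg_-$ into series with constant term $1$ whose other terms have $\theta>0$, $\theta=0$ and $\theta<0$ respectively.
Let $\kappa_\beta$ be the coefficient of $Y^\beta$ in $\qg_\theta$.
The factors are computed recursively by ring operations, so the factorization commutes with the specialization $v=\sqrt q$.

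To prove (1), set $v=\sqrt q$.
For a class $\mathcal C$ of representations, define
\[Z(\mathcal C)=\sum_{M}\frac{v^{E(\udim M,\udim M)}}{|\Aut M|}\,Y^{\udim M},\]
summed over the isomorphism classes in $\mathcal C$.
Multiplying out $\qg_1\cdots\qg_r$ shows that the coefficient of $Y^\beta$ is $v^{E(\beta,\beta)}|R_\beta(q)|/|\GL_\beta(q)|$.
Thus $\qg$ is the value of $Z$ on the class of all representations.

Let $n^L_{MM'}$ be the number of subrepresentations $U\subseteq L$ with $U\cong M'$ and $L/U\cong M$.
Riedtmann's formula \cite{Riedtmann} and \eqref{euler} give
\[\sum_{L}\frac{n^L_{MM'}}{|\Aut L|}=\frac{q^{-E(\udim M,\udim M')}}{|\Aut M|\,|\Aut M'|}.\]
By \eqref{omega E}, it follows that $Z(\mathcal C)Z(\mathcal C')$ is the sum defining $Z$, taken over all $L$, with $L$ weighted by the number of $U\subseteq L$ such that $U\in\mathcal C'$ and $L/U\in\mathcal C$.
Let $\mathcal C_0$ be the class of $\theta$-semistable representations.
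Let $\mathcal C_+$ consist of the representations with $\theta>0$ on all nonzero subrepresentations, and let $\mathcal C_-$ consist of those with $\theta<0$ on all nonzero quotients.
Every $L$ has a unique Harder--Narasimhan filtration $U\subseteq U'\subseteq L$ with $U\in\mathcal C_-$, $U'/U\in\mathcal C_0$ and $L/U'\in\mathcal C_+$.
(Here $U$ and $U'$ are the smallest and largest subrepresentations on which $\theta$ is minimized.)
Hence $\qg=Z(\mathcal C_+)Z(\mathcal C_0)Z(\mathcal C_-)$.
By uniqueness, $\qg_\theta=Z(\mathcal C_0)$, which is (1).

Now let $v$ be an indeterminate again, and let $\mathcal O\subset\Q(v)$ be the ring of rational functions with no pole at $v=1$.
The elements $\tilde X_\beta=Y^\beta/(v-v^{-1})$ satisfy
\[[\tilde X_\beta,\tilde X_\gamma]=\frac{v^{\omega(\beta,\gamma)}-v^{-\omega(\beta,\gamma)}}{v-v^{-1}}\,\tilde X_{\beta+\gamma}.\]
So their formal $\mathcal O$-linear combinations form a Lie algebra $\tilde\g$, which specializes to $\g$ at $v=1$.
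Each $\log\qg_i$ lies in $\tilde\g$ and specializes to $\log\Psi[\e_i]^{1/d_i}$.
By Lemma~\ref{acyc lem}, $\qg$ is an element of $\exp\tilde\g$ that specializes to $g(B)$.
The factorization of $\qg$ at $\theta$ can be carried out inside $\exp\tilde\g$.
Hence $\log\qg_\theta$ lies in $\tilde\g$ and specializes to $\log g(B)_\theta$.
This gives (2).
If $\theta$ is $\alpha$-generic, then $Y^\alpha$ has the same coefficient in $\log\qg_\theta$ as in $\qg_\theta$, which gives (3).
\end{proof}

\begin{lemma}\label{open lem}
In Proposition~\ref{count prop}, if $\kappa_\beta\neq0$, then $|R^\theta_\beta(q)|/|R_\beta(q)|\to1$ as $q\to\infty$.
\end{lemma}
\begin{proof}
By Proposition~\ref{count prop}(1), the ratio is a nonzero rational function of $\sqrt q$.
So it is nonzero for some $q=q_0$, and it suffices to find the limit along one sequence of prime powers.
We use $q=q_0^m$, with $m$ coprime to all of the $d_i$ and all of the nonzero $d_ib_{ij}$.
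For such $m$, the species over $\F_q$ is obtained from the species over $\F_{q_0}$ by extending scalars, and $R_\beta(q)=R_\beta(q_0)\otimes\F_q$.

Let $\Bbbk$ be the algebraic closure of $\F_{q_0}$, and let $\Lambda$ be the tensor algebra of the species over $\F_{q_0}$, which is finite-dimensional.
The affine space $R_\beta(q_0)\otimes\Bbbk$ parametrizes a family of modules over $\Lambda\otimes\Bbbk$.
The simple $\Lambda$-module at $i$ splits into $d_i$ simple modules over $\Bbbk$, and we extend $\theta$ by giving each of them the value $\theta(\e_i)/d_i$.
The semistable points of the family form a Zariski open set $W$, because having a submodule with a given dimension vector is a closed condition.

A point $M\in R_\beta(q)$ is semistable if and only if it lies in $W$.
Indeed, the largest submodule of $M\otimes\Bbbk$ minimizing $\theta$ is Galois invariant, so it is defined over $\F_q$.
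In particular $W$ is nonempty, so its complement lies in a fixed hypersurface.
That hypersurface contains a fraction $O(1/q)$ of the points of $R_\beta(q)$.
\end{proof}

\section{The bipartite double}\label{double sec}
Let $B$ be any exchange matrix.
Its \newword{double} $\bar B$ has two indices $i'$ and $i''$ for each $i\in I$, with $\bar d_{i'}=\bar d_{i''}=d_i$.
Its entries are
\[\bar b_{i'j''}=\delta_{ij}+[b_{ij}]_+\qquad\text{and}\qquad\bar b_{j''i'}=-\delta_{ij}-[-b_{ji}]_+,\]
and all other entries are zero.
Then $\bar B$ is an acyclic exchange matrix.
We put bars on the objects associated to it, and write $\bar g=g(\bar B)$.

Define $f:N\to\bar N$ by $f(\e_i)=\e_{i'}+\e_{i''}$.
We have
\[\bar E(f\e_i,f\e_j)=2d_i\delta_{ij}-d_i(\delta_{ij}+[b_{ij}]_+)=E(\e_i,\e_j),\]
so $f$ preserves $E$, and by \eqref{omega E} it preserves $\omega$.
Thus $X_\beta\mapsto X_{f\beta}$ identifies $G$ with the subgroup of $\bar G$ supported in $f(N)$.
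A vector $x\in\Q^I$ lies in $N^\circ$ if and only if $f(x)$ lies in $\bar N^\circ$, so the two notions of positivity agree under this identification.

Choose positive real numbers $\tau_i$, for $i\in I$, that are linearly independent over $\Q$.
Define $\zeta\in\bar V$ by $\zeta(\e_{i'})=-\tau_i$ and $\zeta(\e_{i''})=\tau_i$.
Then $\zeta^\perp=f(N)$.
So there is an element $h\in G$ with
\[f(h)=\bar g_\zeta.\]
This element describes the scattering diagram of $\bar B$ in an infinitesimal neighborhood of $\zeta$.

Given $\theta\in V$ and $\varepsilon>0$, define $\theta^\varepsilon\in\bar V$ by
\[\theta^\varepsilon(\e_{i'})=-\tau_i+\varepsilon\theta(\e_i)\qquad\text{and}\qquad\theta^\varepsilon(\e_{i''})=\tau_i.\]
Then $\theta^\varepsilon\circ f=\varepsilon\theta$.
A given vector in $\bar N\setminus f(N)$ is killed by $\theta^\varepsilon$ for at most one value of $\varepsilon$.
So for each $K$, we can choose $\varepsilon$ such that $\theta^\varepsilon$ is $2K$-near $\zeta$ and $(\theta^\varepsilon)^\perp=f(\theta^\perp)$.
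We call such an $\varepsilon$ \newword{suitable}.
For suitable $\varepsilon$, Lemma~\ref{local lem}(1) gives
\begin{equation}\label{magnify}
\bar g_{\theta^\varepsilon}\equiv_{2K}f(h_\theta).
\end{equation}

\begin{prop}\label{double prop}
If $\theta$ is $\alpha$-generic, then $g(B)_\theta\le h_\theta$.
\end{prop}
\begin{proof}
We check the hypothesis of Proposition~\ref{compare prop}.
Let $\alpha$ be any primitive vector in $N^+$ and let $\theta=p(\alpha)$.
Fix $K$ and a suitable $\varepsilon$.
Since $\alpha$ is central at $\theta$, the vector $f\alpha$ is central at $\theta^\varepsilon$.
So $w_{\bar g}(\theta^\varepsilon,f\alpha)$ is positive by Corollary~\ref{central cor}.
By \eqref{magnify}, it agrees with $f(\inc_\alpha(h))$ modulo $\equiv_{2K}$.
As $K$ is arbitrary, $\inc_\alpha(h)$ is positive.

It remains to show that $X_{\e_i}$ has coefficient $1/d_i$ in $\log\inc_{\e_i}(h)$.
Take $\alpha=\e_i$ above, so that $\theta^\varepsilon(\e_{i''})=\tau_i=-\theta^\varepsilon(\e_{i'})$.
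By Proposition~\ref{erase prop}, we may compute $w_{\bar g}(\theta^\varepsilon,f\e_i)$ in the submatrix $\begin{bsmallmatrix*}[r]0&1\\-1&0\end{bsmallmatrix*}$ indexed by $\{i',i''\}$.
Since $\bar\omega(\e_{i'},\e_{i''})=d_i$, the element given by Lemma~\ref{acyc lem} for this submatrix is
\[\Psi[\e_{i'}]^{1/d_i}\,\Psi[\e_{i''}]^{1/d_i}\equiv_2\Psi[\e_{i''}]^{1/d_i}\,\exp(X_{f\e_i}/d_i)\,\Psi[\e_{i'}]^{1/d_i}.\]
The right side is the factorization at $\theta^\varepsilon$, so the coefficient is $1/d_i$.
\end{proof}

We now pass from representations of the double to representations of the species of $B$.

\begin{prop}\label{transfer prop}
Let $\theta$ be $\alpha$-generic.
\begin{enumerate}
\item If $g(B)_\theta\not\equiv_K1$, then there is a positive multiple $\beta$ of $\alpha$, with $|\beta|\le K$, such that $R^\theta_\beta(q)\neq\emptyset$ for all sufficiently large $q$.
\item If $X_\alpha$ has coefficient $s>0$ in $\log g(B)_\theta$, then $E(\alpha,\alpha)\le1/s$.
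\end{enumerate}
\end{prop}
\begin{proof}
Choose a suitable $\varepsilon$, so that $\theta^\varepsilon$ is $f\alpha$-generic.
Suppose $g(B)_\theta\not\equiv_K1$.
Since $g(B)_\theta$ is positive, Proposition~\ref{double prop} shows that $h_\theta\not\equiv_K1$.
By \eqref{magnify}, $\bar g_{\theta^\varepsilon}\not\equiv_{2K}1$.
Apply Proposition~\ref{count prop} to $\bar B$ and $\theta^\varepsilon$.
We obtain a positive multiple $\beta$ of $\alpha$ with $|\beta|\le K$ and $\kappa_{f\beta}\neq0$.
By Lemma~\ref{open lem}, the proportion of $\theta^\varepsilon$-semistable points in $\bar R_{f\beta}(q)$ tends to $1$.

A point $\bar M\in\bar R_{f\beta}(q)$ consists of $F_i$-linear maps $\iota_i:\bar M_{i'}\to\bar M_{i''}$ between spaces of equal dimension, together with maps $\bar M_{i'}\otimes_{F_i}F_{ij}\to\bar M_{j''}$ for $b_{ij}>0$.
The proportion of points at which every $\iota_i$ is invertible also tends to $1$.
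So for all large $q$, there is a semistable $\bar M$ with every $\iota_i$ invertible.
Using $\iota_i$ to identify $\bar M_{i'}$ with $\bar M_{i''}$, we obtain a representation $M$ of the species of $B$ with $\udim M=\beta$.
Each subrepresentation $U$ of $M$ gives a subrepresentation of $\bar M$ with dimension vector $f(\udim U)$.
Therefore $\varepsilon\theta(U)=\theta^\varepsilon(f(\udim U))\ge0$, so $M$ is $\theta$-semistable.
This proves (1).

For (2), take $K=|\alpha|$, so that $\beta=\alpha$ above.
Put $e=E(\alpha,\alpha)=\bar E(f\alpha,f\alpha)$.
We may assume that $e>0$.
Since $\theta^\varepsilon$ is $f\alpha$-generic, each semistable $\bar M\in\bar R_{f\alpha}(q)$ is stable.
Its endomorphism ring is a field $F$, and $\Ext^1(\bar M,\bar M)$ is an $F$-vector space.
By \eqref{euler} and the inequality $e>0$, this vector space is zero and $|F|=q^e$.
So $|\Aut\bar M|=q^e-1$.

Now $|\GL_{f\alpha}(q)|/|\bar R_{f\alpha}(q)|=q^e(1+o(1))$.
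Thus the orbit of any such $\bar M$ fills a proportion $1+o(1)$ of $\bar R_{f\alpha}(q)$.
It follows that there is exactly one semistable orbit when $q$ is large, so $\kappa_{f\alpha}(v)=v^e/(v^{2e}-1)$.
By Proposition~\ref{count prop}(3) and \eqref{magnify}, $X_\alpha$ has coefficient $1/e$ in $\log h_\theta$.
Proposition~\ref{double prop} gives $s\le1/e$.
\end{proof}

\section{Walls, $\c$-vectors and roots}\label{proof sec}
Throughout this section, $g=g(B)$.

\begin{proof}[Proof of Theorem~\ref{wall thm}]
By hypothesis $g_\theta\neq1$.
Proposition~\ref{transfer prop}(1) provides a nonzero $\theta$-semistable representation for all large $q$.
A minimal nonzero subrepresentation on which $\theta$ vanishes is $\theta$-stable.
Since $\theta$ is $\alpha$-generic, its dimension vector is $m\alpha$ for some $m\ge1$.

If $\theta$ lies in a cone $C_t$, then by Theorem~\ref{GHKK thm}(3) it is not an interior point.
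So $\alpha=\c_k^+$ for some $k$, and $g_\theta=\Psi[\alpha]^{1/d_k}$.
We can then take $K=|\alpha|$ in Proposition~\ref{transfer prop}(1), which forces $m=1$.
This proves (1).

Theorem~\ref{kac thm} says that $m\alpha$ is a root.
If $m>1$, then $m\alpha$ is imaginary, because real roots are primitive.
A nonzero rational multiple of an imaginary root is again a root whenever it lies in the root lattice \cite[Proposition~5.5]{Kac}.
So $\alpha$ is a root in every case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{root thm}]
Let $\c_k$ be a $\c$-vector of a seed $t$.
It is primitive because it belongs to a basis of $N$.
Choose $\theta$ with $\theta(\c_k)=0$ such that the other values $\theta(\c_l)$ are positive and linearly independent over $\Q$.
Then $\theta$ lies in $C_t$ and is $\c_k^+$-generic, so $g_\theta=\Psi[\c_k^+]^{1/d_k}\neq1$.
By Theorem~\ref{wall thm}, $\c_k^+$ is a root, and hence so is $\c_k$.
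\end{proof}

For Theorem~\ref{gram thm}, we need to know that certain walls continue past the boundary of $C_t$.
Suppose $i\neq j$ and the $\c$-vectors $\c_i$ and $\c_j$ of $t$ have the same sign.
Let $L=\Z\c_i+\Z\c_j$ and $K=\max(|\c_i^+|,|\c_j^+|)$.
Choose $\theta$ vanishing on $L$ such that the values $\theta(\c_l)$ for $l\neq i,j$ are positive and linearly independent over $\Q$.
Then $\theta^\perp=L$.
If $\eta\in V$ and $\eta^\perp\cap L=\Z\alpha$, then $\theta+\varepsilon\eta$ is $\alpha$-generic for all but countably many $\varepsilon$.
In what follows, ``small $\varepsilon$'' means sufficiently small positive $\varepsilon$ outside these countably many values.

\begin{lemma}\label{continue lem}
If $\eta(\c_i)=0$ and $\eta(\c_j)\neq0$, then $g_{\theta+\varepsilon\eta}\equiv_K\Psi[\c_i^+]^{1/d_i}$ for small $\varepsilon$.
The same holds with $i$ and $j$ exchanged.
\end{lemma}
\begin{proof}
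Let $u$ be obtained from $g_\theta$ by deleting the terms of $\log g_\theta$ with $|\beta|>K$.
By Lemma~\ref{local lem}(1), for each $\eta\in V$ we have $g_{\theta+\varepsilon\eta}\equiv_Ku_\eta$ for small $\varepsilon$.
Let $\Sigma\subset L\otimes\R$ be the cone generated by the finite support of $u$.
All three factors of $u$ at $\eta$ are supported in $\Sigma$.

If $\eta(\c_i)=0$ and $\eta(\c_j)>0$, then $\theta+\varepsilon\eta\in C_t$, so $u_\eta\equiv_K\Psi[\c_i^+]^{1/d_i}$.
Thus $\c_i^+\in\Sigma$, and likewise $\c_j^+\in\Sigma$.

Let $\alpha$ span an extreme ray of $\Sigma$, so that $u[\alpha]\not\equiv_K1$.
Because the ray is extreme, $x\mapsto x[\alpha]$ is a homomorphism on the group of elements supported in $\Sigma$.
Applying it to the factorization of $u$ at $\eta$ shows that
\begin{equation}\label{extreme}
u_\eta=u[\alpha]\qquad\text{for every $\eta$ with }\eta^\perp\cap L=\Z\alpha.
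\end{equation}
Write $\alpha=a\c_i^++b\c_j^+$, and suppose $ab<0$.
Since $\c_i$ and $\c_j$ have the same sign, there is an $\eta$ with $\eta(\alpha)=0$ that is positive on both $\c_i$ and $\c_j$.
Then $\theta+\varepsilon\eta$ is in the interior of $C_t$, so $u_\eta\equiv_K1$, contradicting \eqref{extreme}.
Hence $ab\ge0$, and then $a,b\ge0$ because $\alpha\in N^+$.

We conclude that $\c_i^+$ and $\c_j^+$ span the two extreme rays of $\Sigma$.
By \eqref{extreme} with $\alpha=\c_i^+$, the element $u_\eta$ does not depend on the sign of $\eta(\c_j)$.
We have already computed it when that sign is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gram thm}]
For $i=j$, apply Proposition~\ref{transfer prop}(2) at a $\c_i^+$-generic point of $C_t$, where $s=1/d_i$.
This gives $E(\c_i,\c_i)\le d_i$.

Now let $i\neq j$, and keep $\theta$, $L$ and $K$ as above.
Choose $\eta,\eta'\in V$ with
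\[\eta(\c_i^+)=0,\qquad\eta(\c_j^+)=1,\qquad\eta'(\c_i^+)=-1,\qquad\eta'(\c_j^+)=0.\]
Take $\varepsilon$ small enough that Lemma~\ref{continue lem} applies to both $\theta+\varepsilon\eta$ and $\theta+\varepsilon\eta'$, and that both points are $K$-near $\theta$.
Apply Proposition~\ref{transfer prop}(1) at these two points, with degree bounds $|\c_i^+|$ and $|\c_j^+|$ respectively.
For large $q$, we obtain a $(\theta+\varepsilon\eta)$-semistable representation $M$ with dimension vector $\c_i^+$ and a $(\theta+\varepsilon\eta')$-semistable representation $M'$ with dimension vector $\c_j^+$.

Let $\gamma$ be the dimension vector of the image of a morphism $M\to M'$.
The image is a quotient of $M$ and a subrepresentation of $M'$, so
\[(\theta+\varepsilon\eta)(\gamma)\le0\le(\theta+\varepsilon\eta')(\gamma).\]
Since $|\gamma|\le K$ and both points are $K$-near $\theta$, we must have $\theta(\gamma)=0$.
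So $\gamma=a\c_i^++b\c_j^+$ for some integers $a$ and $b$, and the two inequalities say that $b\le0$ and $a\le0$.
Therefore $\gamma=0$.
We have shown that $\Hom(M,M')=0$, so $E(\c_i,\c_j)=E(\c_i^+,\c_j^+)\le0$ by \eqref{euler}.
By symmetry, $E(\c_j,\c_i)\le0$.

Finally, \eqref{omega E} and Theorem~\ref{GHKK thm}(3) give
\[E(\c_i,\c_j)=E(\c_j,\c_i)-d_ib^t_{ij}\le-d_ib^t_{ij}.\]
Together with $E(\c_i,\c_j)\le0$, this says that $E(\c_i,\c_j)\le-d_i[b^t_{ij}]_+=E_{B_t}(\e_i,\e_j)$.
The bounds on the symmetric form follow by adding the inequalities for $(i,j)$ and $(j,i)$.
\end{proof}

\end{document}
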